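\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\M}{\mathcal M}
\newcommand{\barM}{\overline{\mathcal M}}
\newcommand{\barW}{\overline W}
\newcommand{\cW}{\mathcal W}
\newcommand{\cC}{\mathcal C}
\newcommand{\cY}{\mathcal Y}
\newcommand{\dR}{\mathrm{dR}}

\title{Primes of Bad Reduction of Teichm\"uller Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
For each nonsquare discriminant $D>0$, the Weierstrass curve $W_D$ in the moduli space of genus two curves is defined over $\Q$. Set
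$$M(D)=\prod_{\substack{0\le e<\sqrt D\\ e\equiv D\ (2)}}\frac{D-e^2}{4}.$$
We prove that the compactification of $W_D$, together with its cusps, has good reduction at every prime not dividing $2DM(D)$. Kumar and Mukamel had observed this in finitely many cases.

For the family of curves over $W_D$ we find the bad primes exactly: the family has potentially good reduction at $p$ if and only if $p\nmid 2M(D)$.

We also show that a Teichm\"uller curve $V$ of any genus, with trace field $K$ of degree $r$, has potentially good reduction at every prime $p>27^r r|\chi(V)|$ which is unramified in $K$.

The proofs carry over to characteristic $p$ the geometry which underlies Bainbridge's calculation of $\chi(W_D)$.
\end{abstract}

\section{Introduction}

Fix a nonsquare integer $D>0$ congruent to $0$ or $1$ modulo $4$, and let $\OO_D$ be the quadratic order of discriminant $D$. Consider the curves $X$ of genus two such that:
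\begin{itemize}
\item $\operatorname{Jac}(X)$ admits proper real multiplication by $\OO_D$, and
\item one of the eigenforms for this action has a double zero.
\end{itemize}
They form a curve $W'_D\subset\M_2$ defined over $\Q$. Its normalization is the \emph{Weierstrass curve} $W_D$, whose one or two geometric components are Teichm\"uller curves \cite{Mc03,Mc05}. We write $\barW_D$ for the smooth projective curve obtained by forgetting the orbifold structure and filling in the cusps.

The curve $W_D$ lies on the Hilbert modular surface $X_D$, but it is not a Shimura curve, and its uniformizing groups are not arithmetic. The theory of integral models of Shimura curves therefore does not tell us where it has good reduction.

\paragraph{Good reduction.}
Define
$$M(D)=\prod_{\substack{0\le e<\sqrt D\\ e\equiv D\ (2)}}\frac{D-e^2}{4}
\qquad\text{and}\qquad N(D)=2DM(D).$$
Kumar and Mukamel \cite{KM} computed equations for $W_D$ for the fundamental discriminants $D<100$. For $D=21,44,53,56,60,61$ they found that the bad primes of $\barW_D$ divide $N(D)$, and they found the same for the primes at which cusps collide in several examples of genus zero. (Their $N(D)$ omits the factor with $e=0$ and has the same prime divisors as ours.) They left the general case open. Our first result settles it.

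\begin{theorem}\label{thm:curve}
For every nonsquare $D$, the curve $\barW_D$ has a smooth projective model over $\Z[1/N(D)]$ in which the closure of the set of cusps is finite \'etale.
\end{theorem}

\paragraph{The universal family.}
Following Bouw and M\"oller \cite{BM}, one can ask for more: the family of genus two curves should extend over the model and be smooth away from the cusps. The precise definition is in \S\ref{sec:models}. This question has a complete answer, which includes the primes dividing $D$.

\begin{theorem}\label{thm:family}
The family over $W_D$ has potentially good reduction at $p$ if and only if $p\nmid 2M(D)$. In that case it has good reduction over $W(\overline{\mathbb F}_p)[\sqrt D]$.
\end{theorem}

Here $W(\overline{\mathbb F}_p)$ is the ring of Witt vectors. The first few cases are listed in Table~\ref{tab}.

\begin{table}[ht]
\centering
\begin{tabular}{|l|cccccccccc|}
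\hline
$D$&5&8&12&13&17&20&21&24&28&29\\ \hline
$p$&2&2&2,3&2,3&2&2,5&2,3,5&2,3,5&2,3,7&2,5,7\\ \hline
\end{tabular}
\caption{Primes at which the family over $W_D$ does not have potentially good reduction}\label{tab}
\end{table}

\begin{remark}
The ``only if'' statement concerns the family, and is false for the bare curve. For example, $7\mid M(44)$, but the equation $y^2=x^3+x^2+160x+3188$ of $\barW_{44}$ in \cite{KM} is nonsingular modulo $7$.
\end{remark}

\paragraph{Arbitrary Teichm\"uller curves.}
Every Teichm\"uller curve is defined over $\overline\Q$ \cite{Mo06,Mc09}, so it has finitely many bad primes. We bound them in terms of its orbifold Euler characteristic and its trace field.

\begin{theorem}\label{thm:general}
Let $V$ be a Teichm\"uller curve generated by an Abelian differential of any genus, with trace field $K$ of degree $r$. Suppose that $p$ is unramified in $K$ and that
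$$p>27^r\,r\,|\chi(V)|.$$
Then at every place of $\overline\Q$ above $p$, the smooth compactification of $V$ has potentially good reduction, and its cusps have distinct reductions.
\end{theorem}

We make no claim that this bound is sharp.

\paragraph{Outline of proof of Theorem~\ref{thm:family}.}
Bainbridge \cite{Ba} calculated $\chi(W_D)$ by realizing $W_D$ as the zero divisor of a section over a compactification of $X_D$, with poles along the locus $P_D$ of products of elliptic curves. Three geometric facts enter: $W_D$ is transverse to the foliation along which the periods of the eigenform are constant, it is disjoint from $P_D$, and near its cusps it is given by binomial equations. We determine the characteristics in which each fact survives.
\begin{enumerate}
\item In \S\ref{sec:periods} we prove transversality in odd characteristic, with de Rham cohomology in place of periods. This gives smoothness at points representing smooth curves.
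\item In \S\ref{sec:limits} we show that the reduction of $W_D$ can meet $P_D$ only if an isogeny of degree $(D-e^2)/4$ is inseparable. The same integers control the residues of a limiting eigenform. When $p\nmid 2M(D)$, the only singular limit is an irreducible curve with two nodes.
\item In \S\ref{sec:cusps} we obtain an equation $t_1^n=t_2^m$ near such a limit, with $p\nmid nm$. Its branches have smooth normalizations.
\item In \S\ref{sec:bad}, for each $p\mid 2M(D)$, we exhibit a cusp whose fiber acquires an extra node modulo $p$.
\end{enumerate}

\paragraph{Outline of proof of Theorem~\ref{thm:general}.}
Transversality to the foliation gives the identity $\chi=-\int\omega_1$ on which the calculation in \cite{Ba} rests. In terms of line bundles, it says that a Kodaira--Spencer map $L_1^2\to\Omega^1(\log)$ is an isomorphism. In \S\ref{sec:general} we extend this map to a semistable model.
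\begin{enumerate}
\item On a component of the special fiber where the map vanishes, the degree of $L_1$ is divisible by $p$.
\item Hasse invariants bound this degree in terms of $\chi$. For large $p$ the degree is therefore zero.
\item Intersection theory on the model then shows that the map vanishes nowhere, and this forces the stable model to be smooth.
\end{enumerate}

\paragraph{Notes and references.}
Bouw and M\"oller \cite{BM} studied the reduction of the families over $W_{13}$ and $W_{17}$ by means of explicit equations, and asked for a geometric proof of their results. Bogo and Li \cite{BL} describe the non-ordinary locus of certain $W_D$ of genus zero at primes of good reduction; Theorem~\ref{thm:family} identifies such primes. When $K=\Q$, a Teichm\"uller curve is a cover of the modular curve, and Theorem~\ref{thm:general} is a weak form of Beckmann's theorem on three-point covers \cite{Be}. We know of no earlier bound of this kind for $K\ne\Q$.

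The cusps of $W_D$ were classified by McMullen \cite{Mc05}. Sections~\ref{sec:limits} and~\ref{sec:cusps} are arithmetic versions of the analysis of admissible bases and of local equations in \cite[\S\S3, 6--8]{Ba}. Section~\ref{sec:periods} is the hypercohomological proof of period coordinates, as in \cite{Mo08}. Goren and Lauter \cite{GL} bounded the bad primes of CM curves of genus two by studying endomorphisms of a product of elliptic curves, as we do in Lemma~\ref{lem:product}. The use of partial Hasse invariants to compare degrees is in the spirit of \cite{DK}.

\section{Integral models}\label{sec:models}

In this section we define the model of $W_D$ and recall what we need about degenerating Jacobians. Throughout, $k=\overline{\mathbb F}_p$, and $R$ is the ring of integers in a finite extension of $W(k)[1/p]$.

\paragraph{The model.}
The stack $\barM_2$ of stable curves is smooth and proper over $\Z$. Let $\cW$ be the normalization of the closure of $W_D'$ in $\barM_2$, and let $\cW_R$ be the result of the same construction over $R$. These are proper stacks carrying a family of stable curves.

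Let $x\in\cW_R(k)$ represent the curve $X_0$. The universal deformation ring $A$ of $X_0$ is a power series ring in three variables over $R$. Among the variables we may take a smoothing parameter $t_e$ for each node $e$. The completed local ring $S$ of $\cW_R$ at $x$ is the normalization of a two-dimensional domain $A/\mathfrak q$, in which $p$ and all the $t_e$ are nonzero.

\begin{definition}
The family over $W_D$ has \emph{good reduction over $R$} if for every $x\in\cW_R(k)$ we have $S\cong R[[t]]$, with the locus of singular curves in $\operatorname{Spec}S$ either empty or equal, as a set, to $\{t=0\}$. It has \emph{potentially good reduction at $p$} if this holds for some $R$.
\end{definition}

Equivalently, $\cW_R$ is smooth and its reduced locus of singular curves is \'etale over $R$.

\paragraph{Real multiplication.}
Let $\theta=(D+\sqrt D)/2$. It generates $\OO_D$, and its minimal polynomial is
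$$P(t)=t^2-Dt+(D^2-D)/4.$$
The curve $W_D$ embeds in $X_D$ as the locus where the first eigenform has a double zero \cite{Mc03}, \cite[\S1]{Ba}. Thus over $\Q(\sqrt D)$, the universal curve $X$ over $W_D$ comes with:
\begin{itemize}
\item an endomorphism $T$ of $\operatorname{Jac}(X)$, fixed by the Rosati involution, with $P(T)=0$, and
\item a Weierstrass point $w$ such that $T$ acts by $\theta$ on the line of forms with divisor $2w$.
\end{itemize}

\paragraph{Degenerating Jacobians.}
The identity component of the Picard scheme of a stable curve is semi-Abelian. A homomorphism between semi-Abelian schemes over a normal noetherian domain extends from the generic fiber \cite[I.2.7]{FC}. So if $\sqrt D\in R$, then $T$ is defined over $S$, and in particular on $\operatorname{Pic}^0(X_0)$.

The character group of the toric part of $\operatorname{Pic}^0(X_0)$ is the first homology group $\Lambda$ of the dual graph of $X_0$. An oriented node $e$ defines a linear form $\alpha_e\colon\Lambda\to\Z$, the coefficient of the edge $e$. It vanishes exactly when $e$ is separating. We will use the following case of the theory of degenerations.

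\begin{theorem}[{\cite[Chapter II and III.7--8]{FC}}]\label{thm:FC}
Suppose that $\Lambda$ has rank two.
\begin{enumerate}
\item The module of stable differentials on the universal curve over $A$ is canonically $\Lambda\otimes A$. Modulo $t_e$, the form $\alpha_e$ is the residue at $e$.
\item The periods of the Jacobian define a symmetric bimultiplicative pairing $q\colon\Lambda\times\Lambda\to\operatorname{Frac}(A)^\times$ with
$$q(x,y)\in A^\times\cdot\prod_e t_e^{\alpha_e(x)\alpha_e(y)}.$$
\item Let $A\to S'$ be a local homomorphism to a complete normal noetherian local domain in which no $t_e$ vanishes. An endomorphism $T$ of the Jacobian over $S'$ acts on differentials through its action on $\Lambda$. If $T$ is fixed by the Rosati involution, then $q(Tx,y)=q(x,Ty)$ in $\operatorname{Frac}(S')$.
\end{enumerate}
\end{theorem}

\section{Period coordinates in characteristic $p$}\label{sec:periods}

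In this section and the next two, we assume that $p\nmid 2M(D)$ and $R=W(k)[\sqrt D]$. Here we treat the points $x$ for which $X_0$ is smooth.

Since $p$ is odd, the scheme of Weierstrass points is finite \'etale over $S$. Since $S$ is normal, $w$ extends to a section over $S$. By continuity, $T$ acts by $\theta$ on the forms with divisor $2w$. Let $\omega$ be such a form on $X_0$.

\begin{lemma}\label{lem:eigenspace}
The kernel $E$ of $T-\theta$ on $H^1_{\dR}(X_0)$ has dimension two.
\end{lemma}

\begin{proof}
We first check that $p^2\nmid D$. If $p^2\mid D$, take $e=0$ when $D$ is even and $e=p$ when $D$ is odd. As $D$ is not a square, $e<\sqrt D$, and $p$ divides the factor $(D-e^2)/4$ of $M(D)$. This is excluded.

It follows that $\OO_D\otimes W(k)$ is either $W(k)\times W(k)$ or a discrete valuation ring. The first crystalline cohomology group of $X_0$ is a free $W(k)$-module of rank four, on which $T$ has characteristic polynomial $P^2$. In both cases it is therefore free of rank two over $\OO_D\otimes W(k)$. Reducing modulo $p$, we find that $H^1_{\dR}(X_0)\cong(k[t]/P)^2$, and the claim follows.
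\end{proof}

Let $(\widetilde X,\widetilde w,\widetilde\omega)$ be a deformation of $(X_0,w,\omega)$ over $k[\epsilon]/\epsilon^2$ in which $\widetilde\omega$ has divisor $2\widetilde w$. The Gauss--Manin connection gives a derivative $\nabla\widetilde\omega\in H^1_{\dR}(X_0)$.

\begin{lemma}\label{lem:transverse}
If $\nabla\widetilde\omega\in k\omega$, then the deformation $\widetilde X$ is trivial.
\end{lemma}

\begin{proof}
Multiplying $\widetilde\omega$ by a scalar $1+c\epsilon$, we may assume that $\nabla\widetilde\omega=0$. Trivialize $(\widetilde X,\widetilde w)$ over an affine cover $\{U_i\}$. The gluing is given by vector fields $v_{ij}$ which vanish at $w$. Over $U_i$ we have $\widetilde\omega=\omega+\epsilon\eta_i$, where $\eta_i$ vanishes to order at least two at $w$. With a suitable sign convention for the $v_{ij}$,
$$\eta_i-\eta_j=d\bigl(\omega(v_{ij})\bigr),$$
and $\nabla\widetilde\omega$ is the class of the \v Cech--de Rham cocycle $(\eta_i,\omega(v_{ij}))$ \cite{KO}.

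As this class is zero, there are regular functions $g_i$ with $\eta_i=dg_i$ and $\omega(v_{ij})=g_i-g_j$. Those $g_i$ which are defined at $w$ take a common value there. We subtract it from all the $g_i$. Now $dg_i$ vanishes to order at least two at $w$ and $p\neq2$, so $g_i$ vanishes to order at least three. The quotient $u_i=g_i/\omega$ is therefore a regular vector field on $U_i$. Since $v_{ij}=u_i-u_j$, the deformation is trivial.
\end{proof}

\begin{prop}\label{prop:interior}
If $X_0$ is smooth, then $S\cong R[[t]]$.
\end{prop}

\begin{proof}
The point $w$ lifts uniquely to every deformation of $X_0$. The endomorphism $T$ has at most one lift, and its lifting is a closed condition. So there is a quotient $A_1$ of $A$ classifying those deformations to which $T$ lifts and on which it acts by $\theta$ on the forms with divisor $2w$. The map $A\to S$ factors through $A_1$.

Consider a tangent vector to the special fiber of $\operatorname{Spec}A_1$. It gives a deformation with $T\widetilde\omega=\theta\widetilde\omega$, where $\theta\in k$ is constant. The connection commutes with $T$, so $\nabla\widetilde\omega\in E$. We obtain a linear map from the tangent space to $E/k\omega$. It is injective by Lemma~\ref{lem:transverse}, and its target is a line by Lemma~\ref{lem:eigenspace}.

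Hence $A_1$, and with it $A/\mathfrak q$, is a quotient of $R[[t]]$. Since $A/\mathfrak q$ has dimension two, it equals $R[[t]]$. This ring is normal, so it equals $S$.
\end{proof}

\section{Limits of eigenforms in characteristic $p$}\label{sec:limits}

We now suppose that $X_0$ is singular. The goal of this section is to show that it is irreducible with two nodes.

Choose a height one prime of $S$ which contains neither $p$ nor any $t_e$, and let $R'$ be the normalization of the quotient. This is a complete discrete valuation ring. Over it we have a stable curve with special fiber $X_0$, whose generic fiber is a point of $W_D$ in characteristic zero. Scale the eigenform on the generic fiber so that it extends to a stable form with nonzero reduction $\omega_0$. Then $T\omega_0=\theta\omega_0$.

Let $w_0\in X_0$ be the specialization of $w$. As a section of the dualizing sheaf, $\omega_0$ vanishes at $w_0$. If $w_0$ is a smooth point, then it vanishes there to order at least two, possibly identically on the component.

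\begin{lemma}\label{lem:separating}
The point $w_0$ is not a separating node.
\end{lemma}

\begin{proof}
The hyperelliptic involution preserves both branches at a separating node $e$ and acts by $-1$ on their tangent lines. As $p$ is odd, we can choose formal coordinates in which the curve is $uv=t_e$ and the involution is $(u,v)\mapsto(-u,-v)$. A fixed section through the node would have $u=v=0$. But $t_e\neq0$ in $R'$.
\end{proof}

The endomorphism $T$ acts on $\Lambda$, and $P$ has no rational root. So $\Lambda$ has rank zero or two.

\paragraph{The product locus.}
If the rank is zero, then $X_0$ is a union of two elliptic curves $E_1$ and $E_2$ meeting in one point.

\begin{lemma}\label{lem:product}
This case does not occur.
\end{lemma}

\begin{proof}
The Jacobian is $E_1\times E_2$ with the product polarization. A self-dual endomorphism of an elliptic curve is an integer, even if the curve is supersingular. So
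$$T=\begin{pmatrix}a&\phi\\ \widehat\phi&b\end{pmatrix},\qquad a,b\in\Z,\quad \phi\colon E_2\to E_1.$$
We have $\phi\ne0$, since otherwise $P(a)=0$. The equation $P(T)=0$ then gives $a+b=D$ and $\deg\phi=ab-(D^2-D)/4$. Thus
$$\deg\phi=\frac{D-(a-b)^2}{4}.$$
This is a factor of $M(D)$, so $\phi$ and $\widehat\phi$ are separable.

By Lemma~\ref{lem:separating}, $w_0$ is a smooth point of one component, say $E_2$. The restriction of $\omega_0$ to $E_2$ is a regular form with a zero, so it vanishes. Hence $\omega_0$ is pulled back from a nonzero form $\eta$ on $E_1$. Restricting $T\omega_0=\theta\omega_0$ to $E_2$ gives $\phi^*\eta=0$, which contradicts separability.
\end{proof}

\paragraph{Residues.}
We may now assume that $\Lambda$ has rank two. There are three possibilities for $X_0$:
\begin{enumerate}
\item an irreducible rational curve with two nodes;
\item two smooth rational curves meeting in three points;
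\item two rational curves, each with one node, meeting in one point.
\end{enumerate}
In each case, any two distinct nonseparating nodes give a basis of $\Lambda^\vee$. Orient $\Lambda$, and define an integral quadratic form on $\Lambda^\vee$ by
$$Q(\alpha)=\alpha\wedge(\alpha\circ T)\in\textstyle\bigwedge^2\Lambda^\vee\cong\Z.$$
Its discriminant is $(\operatorname{tr}T)^2-4\det T=D$. In particular it does not represent zero nontrivially.

\begin{lemma}\label{lem:residues}
Let $e$ be a nonseparating node.
\begin{enumerate}
\item There is a nonseparating node $f$ with $Q(\alpha_e)Q(\alpha_f)<0$.
\item The integer $Q(\alpha_e)$ is prime to $p$.
\item The residue of $\omega_0$ at $e$ is not zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ell_f>0$ be the valuation of $t_f$ in $R'$. By Theorem~\ref{thm:FC}, $T$ is self-adjoint for the pairing $\sum_f\ell_f\,\alpha_f(x)\alpha_f(y)$. This says that
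$$\sum_f\ell_f\,Q(\alpha_f)=0.$$
The term with $f=e$ is nonzero, which proves (1).

In the basis $\alpha_e,\alpha_f$, we have $Q=ax^2+bxy+cy^2$ with $a=Q(\alpha_e)$ and $ac<0$. So $|ac|=(D-b^2)/4$ is a factor of $M(D)$, which proves (2).

Suppose that $\alpha_e(\omega_0)=0$. Then the kernel of $\alpha_e$ on $\Lambda\otimes k$ is the line spanned by $\omega_0$, and is invariant under $T$. It follows that $\alpha_e\circ T$ is proportional to $\alpha_e$ modulo $p$. This means that $p\mid Q(\alpha_e)$, contrary to (2).
\end{proof}

\begin{prop}\label{prop:limits}
The curve $X_0$ is irreducible with two nodes. The form $\omega_0$ has nonzero residues at both nodes and a double zero at a smooth point.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:residues}, $\omega_0$ generates the dualizing sheaf at each nonseparating node. Together with Lemma~\ref{lem:separating}, this shows that $w_0$ is a smooth point. So $\omega_0$ vanishes there to order at least two.

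In case (2), $\omega_0$ has exactly three simple poles on each component, so it has just one simple zero on each. In case (3), it has exactly two simple poles on the normalization of each component, so it has no zero at a smooth point. Only case (1) remains.
\end{proof}

\section{Local coordinates at the cusps}\label{sec:cusps}

In this section we find equations for $\cW_R$ near a curve as in Proposition~\ref{prop:limits}, and complete the proof of good reduction.

For $s\neq0,1,\infty$, let $X(s)$ be the curve obtained from $\PP^1$ by gluing $0$ to $1$ and $s$ to $\infty$. The stable form on $X(s)$ with residue $1$ at $0$ and residue $\lambda$ at $s$ is
\begin{equation}\label{eq:form}
\left(\frac1z-\frac1{z-1}+\frac\lambda{z-s}\right)dz
=\frac{\lambda z^2-(1+\lambda)z+s}{z(z-1)(z-s)}\,dz .
\end{equation}
The discriminant of its numerator is $(1+\lambda)^2-4\lambda s$.

\begin{prop}\label{prop:cusps}
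If $X_0$ is singular, then $S\cong R[[t]]$, and the locus of singular curves is $\{t=0\}$.
\end{prop}

\begin{proof}
Write $A=R[[t_1,t_2,s-s_0]]$ with $s_0\in R$, in such a way that the curve over $t_1=t_2=0$ is $X(s)$. Orient the nodes so that $\alpha_1$ and $\alpha_2$ are the residues at $0$ and $s$.

\emph{The double zero.} Let $\omega\in\Lambda\otimes R$ be a primitive eigenvector of $T$ with eigenvalue $\theta$. By Theorem~\ref{thm:FC}, it is a stable form on the universal curve over $A$, and over $S$ it is the eigenform. Its reduction is proportional to $\omega_0$. By Proposition~\ref{prop:limits} we may normalize it so that $\alpha_1(\omega)=1$ and $\alpha_2(\omega)=\lambda\in R^\times$.

The only zero of $\omega_0$ is the double zero at the smooth point $w_0$. By Weierstrass preparation, the zero scheme of $\omega$ is defined by a monic quadratic polynomial over $A$. Its discriminant $\Delta$ vanishes in $S$. By \eqref{eq:form}, modulo $(t_1,t_2)$ the element $\Delta$ is a unit times $(1+\lambda)^2-4\lambda s$. Since $4\lambda$ is a unit,
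$$A/(\Delta)\cong R[[t_1,t_2]].$$

\emph{The real multiplication.} Let $x_1,x_2$ be the basis of $\Lambda$ dual to $\alpha_1,\alpha_2$, and put $q_{ij}=q(x_i,x_j)$. Then $q_{12}$ is a unit of $A$, and $q_{ii}$ is a unit times $t_i$. Write
$$Tx_1=ax_1+mx_2,\qquad Tx_2=nx_1+bx_2.$$
Up to a common sign, $Q(\alpha_1)=n$ and $Q(\alpha_2)=-m$. By Lemma~\ref{lem:residues}, $m$ and $n$ have the same sign and are prime to $p$. The relation $q(Tx_1,x_2)=q(x_1,Tx_2)$ reads
$$q_{12}^{a}\,q_{22}^{m}=q_{11}^{n}\,q_{12}^{b}.$$
Replacing $m$ and $n$ by their absolute values, we find that $t_1^n=ut_2^m$ in $S$ for some $u\in A^\times$. Since $p\nmid n$ and $k$ is algebraically closed, $u$ has an $n$th root, which we absorb into $t_1$.

\emph{The branches.} We have shown that the two-dimensional domain $A/\mathfrak q$ is a quotient of
$$R[[t_1,t_2]]/(t_1^n-t_2^m).$$
Let $g=\gcd(m,n)$. As $p\nmid g$, we have a factorization
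$$t_1^n-t_2^m=\prod_{\zeta^g=1}\bigl(t_1^{n/g}-\zeta t_2^{m/g}\bigr)$$
over $R$. After multiplying $t_1$ by a root of unity, the quotient by any one factor becomes the subring $R[[t^{m/g},t^{n/g}]]$ of $R[[t]]$, with $t_1=t^{m/g}$ and $t_2=t^{n/g}$. So $A/\mathfrak q$ is such a subring, and its normalization is $S=R[[t]]$. The locus $t_1t_2=0$ is $\{t=0\}$.
\end{proof}

Propositions~\ref{prop:interior} and~\ref{prop:cusps} show that the family has good reduction over $W(k)[\sqrt D]$ whenever $p\nmid2M(D)$.

\begin{proof}[Proof of Theorem~\ref{thm:curve}]
We take as our model the coarse space of $\cW$ over $\Z[1/N(D)]$. It is finite over the coarse space of $\barM_2$, so it is projective.

Let $p\nmid N(D)$. Then $\sqrt D\in W(k)$, so $R=W(k)$. The map $\Z_{(p)}\to W(k)$ is regular, so closure, normalization and passage to the coarse space all commute with this base change. The completed local rings of the coarse space over $R$ are therefore of the form $R[[t]]^G$, for a finite group $G$ of $R$-automorphisms.

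Put $t'=\prod_{\gamma\in G}\gamma(t)$. Its reduction has order $|G|$ in $t$, so $R[[t]]$ is free of rank $|G|$ over $R[[t']]$. Thus $R[[t]]^G$ is finite and birational over the normal ring $R[[t']]$, and the two rings are equal. So the model is smooth at $p$. At a cusp, the section $t=0$ maps to the section $t'=0$, so the closure of the cusps is \'etale at $p$.
\end{proof}

\section{Bad primes}\label{sec:bad}

We now prove the remaining implication of Theorem~\ref{thm:family}. In this section $R$ is arbitrary.

\begin{lemma}\label{lem:equisingular}
Suppose that the family has good reduction over $R$, and that $X(s)$ is the fiber over a cusp. Then $s$ is integral over $R$.
\end{lemma}

\begin{proof}
Let $x$ be the specialization of the cusp, so that $S=R[[t]]$ and the cusp is $t=0$. The smoothing parameter of each node of $X_0$ vanishes only along $t=0$. It is therefore a unit times a positive power of $t$. So every node of $X_0$ persists along the cusp, and $X_0$ has exactly two nodes.

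If $s$ were not integral, the points $s$ and $\infty$ would come together. The stable reduction of $X(s)$ would then have a third, separating node.
\end{proof}

We use the following consequence of the classification of cusps \cite[Theorem~4.1]{Mc05}, in the form given in \cite[\S\S7--8]{Ba}. Suppose that $b^2-4c=D$, with $c<0$ and $1+b+c<0$. Then $W_D$ has a cusp whose fiber is irreducible with two nodes, and at which the eigenform has residues $1$ and $\lambda$, where $\lambda$ is the positive root of $\lambda^2+b\lambda+c$.

For $0\le e<\sqrt D$ with $e\equiv D\pmod 2$, the hypotheses hold with $b=-e$ and $c=(e^2-D)/4$. By \eqref{eq:form}, the fiber over the resulting cusp is $X(s)$ with
\begin{equation}\label{eq:s}
s=\frac{(1+\lambda)^2}{4\lambda},\qquad \lambda=\frac{e\pm\sqrt D}{2}.
\end{equation}
Both signs occur, because $W_D'$ is defined over $\Q$.

\begin{proof}[End of proof of Theorem~\ref{thm:family}]
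Suppose that $p\mid M(D)$, and choose $e$ with $p\mid(D-e^2)/4$. The two values of $\lambda$ in \eqref{eq:s} are algebraic integers whose product is divisible by $p$. So one of them has positive valuation, and for that one $s$ is not integral.

Suppose now that $p=2$ and $M(D)$ is odd. If $D$ were even, then $D/4$ and $D/4-1$ would both divide $M(D)$. So $D$ is odd, and we may take $e=1$. The norm of $1+\lambda$ is $2+(1-D)/4$, which is odd. Thus $1+\lambda$ is a unit, and again $s$ is not integral.

In both cases Lemma~\ref{lem:equisingular} shows that the family has good reduction over no $R$.
\end{proof}

\section{Teichm\"uller curves in any genus}\label{sec:general}

In this section we prove Theorem~\ref{thm:general}. We fix $V$, $K$, $r$ and $p$ as in its statement, and a place of $\overline\Q$ above $p$. We enlarge $R$ whenever necessary.

\subsection{The modular embedding}

By M\"oller \cite{Mo06}, the Jacobians over $V$ have an isogeny factor of dimension $r$ with real multiplication by $K$. Its period map to $\mathbb H^r$ has the identity as its first coordinate. The Veech group acts on the rational homology $K^2$ of this factor, and preserves an $\OO_K$-lattice in it.

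Let $C\to V$ be the Galois cover on which the action on this lattice is trivial modulo $3$. It is a curve without orbifold points, with at least one cusp, and with unipotent monodromy at its cusps. Its degree over $V$ is at most $|\mathrm{SL}_2(\OO_K/3)|<27^r$. A hyperbolic orbifold with a cusp has $|\chi|\ge1/6$, so our hypothesis gives $p\geq5$ and $p>r|\chi(C)|$. Hence
\begin{equation}\label{eq:plarge}
p-2>\tfrac12\,r\,|\chi(C)|.
\end{equation}

The curve $C$ maps to a Hilbert modular variety for $\OO_K$ with level $3$ structure. The family of curves is defined over $\overline\Q$ \cite{Mo06,Mc09}, and therefore so is this map. We need the following standard description of the target.

\begin{theorem}[{\cite{Ra,Ch,Go}; see also \cite[\S\S2--3]{TX}}]\label{thm:HB}
This Hilbert modular variety has a smooth projective toroidal compactification $\cY$ over $R$, whose boundary $\partial$ is a relative divisor with simple normal crossings. It has the following properties.
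\begin{enumerate}
\item For each of the $r$ embeddings $i\colon\OO_K\to W(k)$, there is a rank two bundle $H_i$ with an integrable connection, having logarithmic poles along $\partial$ and commuting nilpotent residues. It contains a line subbundle $L_i$ with $H_i/L_i\cong L_i^{-1}$. These extend the eigenspaces of de Rham cohomology and of the Hodge bundle.
\item The bundle $\bigotimes_iL_i$ has positive degree on every complete curve in $\cY_k$ which is not contained in $\partial$.
\item Let $i^-$ be the composite of $i$ with the inverse of Frobenius. On $\cY_k$ there is a partial Hasse invariant $h_i\colon L_i\to L_{i^-}^{p}$. It vanishes nowhere on $\partial$, and on its zero locus $L_i\cong L_{i^-}^{-p}$.
\item The open strata of $\partial_k$ are tori. The formal completion of $\cY$ along a connected component of $\partial$ is the quotient of a formal torus embedding by a group of units acting freely and discontinuously. This torus embedding carries a monomial whose zero set is exactly its boundary.
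\end{enumerate}
\end{theorem}

The isomorphism in (3) holds because on the zero locus of $h_i$, the bundle $L_i$ is the kernel of Verschiebung on $H_i$, and this kernel is the image of Frobenius. The monomial in (4) is any one with totally positive exponent.

\paragraph{A semistable model.}
By stable reduction for maps \cite{AO}, the map from $C$ extends to a stable map to $\cY$ over $R$, with the cusps as marked points. Let $\cC$ be the minimal resolution of its source. This is a regular semistable model, and the cusps form a union $\Sigma$ of disjoint sections. We pull back the bundles of Theorem~\ref{thm:HB} to $\cC$ without changing their names, and set
$$\mathcal K=\omega_{\cC/R}(\Sigma).$$

Let $B$ be the normalization of a component of the special fiber. Its \emph{special points} are those lying over nodes or cusps. The bundle $\mathcal K|_B$ consists of the forms with at most simple poles at the special points. We call $B$ a \emph{boundary component} if it maps into $\partial$.

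The inverse image of $\partial$ in $\cC$ is a divisor, supported on $\Sigma$ and the boundary components. So each $H_i$ inherits a connection with values in $\mathcal K$. Its second fundamental form is the Kodaira--Spencer map
$$\kappa_i\colon L_i^2\to\mathcal K.$$
Let $i=1$ correspond to the first coordinate of the period map. This coordinate is the identity and the monodromy at each cusp is a nontrivial unipotent, so $\kappa_1$ is an isomorphism on the generic fiber. Therefore
\begin{equation}\label{eq:KS}
\mathcal K\cong L_1^2(Z),
\end{equation}
where the divisor $Z$ of $\kappa_1$ is effective and supported on the special fiber.

\subsection{Degrees on the special fiber}

Write $d_i(B)=\deg L_i|_B$.

\begin{lemma}\label{lem:small}
We have $|d_i(B)|<p$ for all $i$ and $B$. If $B$ is a boundary component, then $d_i(B)=0$ for all $i$.
\end{lemma}

\begin{proof}
On a boundary component the $h_i$ are isomorphisms. So $d_i=pd_{i^-}$ for all $i$, and all these degrees vanish.

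For any $B$, we have $d_i\le pd_{i^-}$ if $h_i$ is not identically zero on $B$, and $d_i=-pd_{i^-}$ if it is. In either case, $d_{i^-}<0$ implies $|d_i|\ge p|d_{i^-}|$. So the absolute values of the negative $d_i$ sum to at most $p^{-1}\sum_i|d_i|$. It follows that
\begin{equation}\label{eq:cone}
\Bigl(1-\frac2p\Bigr)\sum_i|d_i(B)|\le\sum_id_i(B).
\end{equation}

On the generic fiber, $\deg L_i\le|\chi(C)|/2$. Indeed, if $\kappa_i\neq0$ this holds because $\deg\mathcal K=|\chi(C)|$. If $\kappa_i=0$, then $L_i$ has a connection with zero residues, so it has degree zero.

The special fiber is reduced. Summing \eqref{eq:cone} over its components and using \eqref{eq:plarge}, we get
$$\sum_B\sum_i|d_i(B)|\le\frac p{p-2}\cdot\frac{r|\chi(C)|}2<p.\qedhere$$
\end{proof}

\begin{lemma}\label{lem:flat}
If $\kappa_i$ vanishes identically on $B$, then $d_i(B)=0$.
\end{lemma}

\begin{proof}
In this case the connection on $H_i|_B$ preserves $L_i|_B$. Its residues at the special points are integral combinations of commuting nilpotent operators. So they are nilpotent, and they vanish on the line $L_i$.

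Thus $L_i|_B$ has a regular connection. Applying the residue theorem to the logarithmic derivative of a rational section gives $d_i(B)=0$ in $k$. So $p\mid d_i(B)$, and Lemma~\ref{lem:small} finishes the proof.
\end{proof}

\begin{lemma}\label{lem:nef}
We have $\deg\mathcal K|_B\ge0$ for every $B$.
\end{lemma}

\begin{proof}
Otherwise $B$ is a rational curve with a single special point. The resolution adds only rational curves with two special points, so $B$ belongs to the stable map, and its map to $\cY$ is not constant.

Suppose that $B$ is not a boundary component. By Theorem~\ref{thm:HB}(2), some $d_i(B)$ is positive. Then $\kappa_i$ vanishes on $B$ for reasons of degree, which contradicts Lemma~\ref{lem:flat}.

Suppose that $B$ is a boundary component. An irreducible component of $\partial$ which does not contain the image of $B$ pulls back to a divisor meeting $B$ only at its special point. The complement $\mathbb A^1$ of this point therefore maps to a single open stratum. That stratum is a torus, so the map is constant, a contradiction.
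\end{proof}

\begin{prop}\label{prop:KS}
The map $\kappa_1$ is an isomorphism on all of $\cC$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:flat}, $L_1$ has degree zero on every component of $Z$. Intersecting \eqref{eq:KS} with $Z$ and using Lemma~\ref{lem:nef}, we obtain
$$Z^2=\mathcal K\cdot Z\ge0.$$
The intersection form on the special fiber is negative semidefinite, and only multiples of the whole fiber have square zero. So if $Z\ne0$, it contains every component. Then $L_1$ has total degree zero. But its degree on the generic fiber is $|\chi(C)|/2>0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}}

We first show that every node of the special fiber lies on a boundary component. Otherwise there is a node $uv=0$ which does not map to $\partial$. The connection is regular near it, so $\kappa_1$ factors through $\Omega^1_{\cC/R}$. The image of this sheaf in $\mathcal K$ is $(u,v)\,du/u$. So $\kappa_1$ vanishes at the node, contrary to Proposition~\ref{prop:KS}.

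By Proposition~\ref{prop:KS} and Lemma~\ref{lem:small}, $\mathcal K$ has degree zero on each boundary component. Its total degree is positive, so the boundary components do not fill the fiber. Each of them is therefore a smooth rational curve with two special points, and their union is a disjoint union of chains. At least one end of each chain is attached to the rest of the fiber.

Suppose that some chain $B_1,\dots,B_m$ is attached at both ends. Then it contains no cusp. It is simply connected, so the map from its formal neighborhood to $\cY$ lifts to the torus embedding of Theorem~\ref{thm:HB}(4). The monomial pulls back to a function on this neighborhood with divisor $F=\sum n_jB_j$, where every $n_j$ is positive. As $F$ is principal there, $F\cdot B_j=0$ for each $j$, and so $F^2=0$. This is impossible, since $F$ is nonzero and is not supported on the whole fiber.

Every chain is thus attached at one end and carries one cusp at the other. We contract the chains, starting from their free ends. Distinct chains contract to distinct smooth points, and no node remains. The result is a smooth model of the compactification of $C$ in which the cusps are disjoint sections.

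This is the stable model of the pointed curve, so the Galois group $G$ of $C\to V$ acts on it. The quotient is smooth over $R$, by the calculation of $R[[t]]^G$ in \S\ref{sec:cusps}. The cusps of $V$ are the $G$-orbits of cusps of $C$, and distinct orbits remain disjoint in the special fiber. So they have distinct images in the special fiber of the quotient. \qed

\end{document}
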